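\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{inftheorem}{Informal Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bk}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dev}{dev}

\title{Hard Spheres near Close Packing:\\ the Free-Volume Law in the Thermodynamic Limit}
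\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how the pressure $p$ of an infinite system of hard spheres diverges as the density $\rho$ approaches its close-packing value $\rho_{\rm cp}$. In dimensions $d=2,3,8,24$ we prove the free-volume law $p/\rho\sim d/(1-\rho/\rho_{\rm cp})$, which Salsburg and Wood derived in 1962 for a fixed number of particles. We also identify the entropy per particle up to an error that tends to zero. No crystalline order is assumed. The proof treats the gaps between neighboring spheres as the non-regular coordinates of a constrained Gibbs measure. On a good set, the weight of a block of particles is a bounded perturbation of a product of exponentials in the linearized gaps. A sharp stability form of the sphere packing theorems shows that almost every block is good, and the Brunn--Minkowski inequality shows that separating the blocks creates no entropy.
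\end{abstract}

\section{Introduction}

We consider the uniform distribution on arrangements of $N$ non-overlapping balls of diameter one with centers in a region $U\subset\R^d$. Its normalizing constant is
\begin{equation}
Z(N,U)=\frac1{N!}\vol\bigl\{(y_1,\dots,y_N)\in U^N:\ |y_i-y_j|\ge1\text{ for }i\ne j\bigr\}.
\end{equation}
When $U$ grows and the volume per particle tends to $v=1/\rho$, the quantity $N^{-1}\log Z(N,U)$ converges to the entropy $s(v)$. The pressure, at temperature one, is $p=s'(v)$. Let $v_0=1/\rho_{\rm cp}$ be the volume per particle in a densest packing, and write $v=v_0(1+\eps)$. Our aim is to describe $s$ and $p$ as $\eps\to0$.

The classical prediction is the \emph{free-volume law}
\begin{equation}\label{eq:law}
\frac p\rho\sim\frac d{1-\rho/\rho_{\rm cp}} .
\end{equation}
It expresses the idea that each particle rattles in a cage of width proportional to $\eps$. It is exact for rods on a line, it agrees with simulations of disks and spheres \cite{AHY}, and it is the standard description of hard particles near jamming \cite{TS}.

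\paragraph{The order of limits.}
Salsburg and Wood \cite{SW} derived \eqref{eq:law} by fixing $N$ and letting $\eps\to0$. The configurations near a jammed packing then form a shrinking polytope. That argument needs $\eps N\ll1$, because otherwise the spare volume can be spent on vacancies and other defects. The equation of state is defined by the opposite order, $N\to\infty$ first. To our knowledge, \eqref{eq:law} has not been proved in this order for spheres in any dimension $d\ge2$.

It would not be enough to show that $s=d\log\eps+O(1)$. The function $d\log\eps+\frac1{10}\sin\log\eps$ is concave and has this form, but its derivative is not asymptotic to $d/\eps$. We therefore identify the constant term of the entropy.

\paragraph{Gaps as non-regular coordinates.}
Our starting point is an idea of Wang, Chen and Chewi \cite{WCC}. They study densities proportional to $\exp(n\ell)$ on an orthant, where some coordinates of the mode lie on the boundary and $\ell$ has strictly negative slope in those coordinates. Such \emph{non-regular} coordinates live on the scale $1/n$. On a good set around the mode, the density is a bounded perturbation of a product measure whose non-regular factors are exponential. This already yields useful estimates when the dimension is too large for a Laplace approximation.

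Dense hard spheres have the same structure. The pressure plays the role of $n$, the gaps between neighbors are constrained to be non-negative, and the volume increases linearly in each gap. There are two new obstacles. The number of non-regular coordinates tends to infinity before $n$ does, so no single good set carries most of the mass. Moreover, there are more gaps than degrees of freedom, so the product of exponentials is restricted to a subspace.

\paragraph{Our contributions.}
We first show that two deterministic assumptions on dense packings imply an expansion of the entropy, and hence \eqref{eq:law}. The good-set decomposition is applied to cubes of fixed size, and the resulting integral estimates are multiplied over the cubes. This multiplication takes the place of the tensorization of Poincar\'e inequalities in \cite{WCC}. We then verify the assumptions for $d=2,3,8,24$, which are all the dimensions $d\ge2$ in which the densest packing is known to us.

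Three limitations should be noted. We obtain no rate of convergence. We prove neither long-range order nor a phase transition. In dimension three, we rely on the computer-assisted theorems of Hales and Ferguson, and our constant is a supremum over all stackings of hexagonal layers; we do not show that the face-centered cubic stacking is best, as simulations indicate \cite{MH}.

\subsection{Related works}

\paragraph{The high-density equation of state.}
The closest earlier work is \cite{SW}, together with its development in \cite{SSK,SS}, where the polytopes of finite systems are used to estimate the high-density free energy. Confining each particle to its own cell gives the classical bound $s\ge d\log\eps-O(1)$. Hoover \cite{Hoover} bounded the free energy of hard parallel squares and cubes, and Fisher \cite{Fisher} showed how convexity turns such bounds into bounds on the pressure. We use Fisher's argument in Corollary~\ref{cor:pressure}. Recent work in physics computes the hard-disk pressure from formulas for the free volume and compares it with simulations \cite{PBT}.

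\paragraph{Hard cores at high activity.}
For hard-core models on a lattice, Pirogov--Sinai theory gives crystallization and convergent expansions \cite{JL,He,BHW}; the criteria in \cite{He} are modeled on Hales's scoring function. These models have discrete ground states and no continuous rattling, which is the source of \eqref{eq:law}. For disks in the continuum, Magazinov \cite{Mag} used the excess area of Voronoi cells to prove percolation at high activity.

\paragraph{Stability of optimal packings.}
We use the packing theorems of \cite{FT,Hales05,Hales12,Via,CKMRV} as inputs. Stability in dimensions $8$ and $24$ was studied in \cite{BRR}. We need a form in which the linear dependence on the gaps has the sharp coefficient, and we derive it in Appendix~\ref{app:check}.

\paragraph{Gradient models.}
Our linearized model is a convex gradient model with vector spins and hard constraints. For scalar gradient models, the independence of the free energy from boundary conditions is studied in \cite{FS,Sheffield}. Proposition~\ref{prop:brick} is a statement of this kind, proved by Minkowski symmetrization.

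\subsection{Notation}
Throughout, $d\in\{2,3,8,24\}$. A \emph{packing} is a set with mutual distances at least one. We write $B(z,R)$ for a closed ball, $Q_R=[-R/2,R/2)^d$, and $|S|$ for the cardinality of a finite set. The letter $C$ denotes a constant that depends only on $d$ and may change from line to line. Subscripts, as in $C_L$, indicate further dependence.

\subsection{Main results}

The first result is general; see Theorem~\ref{thm:main} for the formal statement.

\begin{inftheorem}
Suppose that, in every packing with relative excess volume $\eps$, all but a fraction $O(\sqrt\eps)$ of the particles have nearly crystalline neighborhoods. Suppose also that the excess volume bounds the sum of the gaps in these neighborhoods, with the coefficient attained by a dilated crystal. Then
\[
s\bigl(v_0(1+\eps)\bigr)=d\log\eps+c_d+o(1)\qquad\text{as }\eps\to0,
\]
where $c_d$ is the largest logarithmic volume per particle of the polytopes obtained by linearizing the constraints around a densest crystal.
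\end{inftheorem}

The second result removes the assumptions; see Theorem~\ref{thm:check} and Corollary~\ref{cor:pressure}.

\begin{inftheorem}
For hard disks, and for hard spheres in dimensions $3$, $8$ and $24$, the expansion above holds unconditionally, and so does the free-volume law \eqref{eq:law}.
\end{inftheorem}

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:linear} studies the linearized model. Section~\ref{sec:main} proves the decomposition on the good set and the entropy expansion, and Section~\ref{sec:app} gives the applications. The appendices prove a rigidity lemma and check the assumptions.

\section{Preliminaries}\label{sec:prelim}

We use two classical results.

\begin{lemma}[Thermodynamic limit {\cite[Chapter 3]{Ruelle}}]\label{lem:thermo}
Let $U$ be a parallelepiped and $v>v_0$. If $r\to\infty$ and $\vol(rU)/N\to v$, then $N^{-1}\log Z(N,rU)$ converges to a finite limit $s(v)$ that does not depend on $U$. The function $s$ is concave.
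\end{lemma}

By $p$ we mean any number between the one-sided derivatives of $s$.

\begin{lemma}[Brunn--Minkowski \cite{Gardner}]\label{lem:BM}
For bounded convex sets $K_1,\dots,K_m\subset\R^k$, we have $\vol\bigl(\frac1m(K_1+\dots+K_m)\bigr)\ge\prod_i\vol(K_i)^{1/m}$.
\end{lemma}

A \emph{crystal} $\Lambda$ is an isometric copy of one of the following densest packings, scaled to have minimal distance one. Its points are \emph{sites}. A \emph{contact} is a pair of sites at distance one, and each site is in $\tau$ contacts.
\begin{center}
\begin{tabular}{lcccc}
\toprule
$d$&2&3&8&24\\ \midrule
crystal&triangular lattice&any Barlow packing&$E_8$ lattice&Leech lattice\\
$v_0$&$\sqrt3/2$&$1/\sqrt2$&$2^{-4}$&$2^{-24}$\\
$\tau$&6&12&240&196560\\ \bottomrule
\end{tabular}
\end{center}
A Barlow packing is a close-packed stack of translates of a triangular lattice $\Gamma$. These layers, which we call horizontal, are at distance $\sqrt{2/3}$. We set
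\[
\lambda=2d/\tau .
\]
The following facts are standard \cite{CS}.
\begin{itemize}
\item[(C1)] The unit vectors $a$ from a site to its neighbors satisfy $\sum a=0$ and $\sum aa^{\mathsf T}=(\tau/d)I$.
\item[(C2)] Distinct sites not in contact are at distance at least $\sqrt{3/2}$. Every point of space is within $1/\sqrt2$ of a site.
\item[(C3)] For $d\ne3$, the lattice has a basis $b_1,\dots,b_d$ of unit vectors, and its isometry group is transitive on contacts.
\item[(C4)] For $d=3$, the contacts are the edges of a tiling by regular tetrahedra and octahedra, with two of each around every edge. We let $0,b_1,b_2,b_3$ be a regular tetrahedron such that $b_1,b_2$ generate $\Gamma$.
\end{itemize}

\begin{definition}[Linearized gaps]
A \emph{field} is a map $u$ from a set of sites to $\R^d$. Its gap on a contact $e=\{x,x'\}$ is
\[
g_e(u)=\ip{x'-x}{u(x')-u(x)} .
\]
A field is \emph{admissible} if all its gaps are non-negative. It is \emph{trivial} if $u(x)=Wx+b$ with $W$ skew-symmetric. We write $e\subset U$ if both sites of $e$ lie in $U$.
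\end{definition}

\begin{lemma}[Rigidity]\label{lem:rigid}
For every crystal $\Lambda$, every $z\in\R^d$ and every $R\ge2$, there is a set $P$ with $\Lambda\cap B(z,R)\subset P\subset\Lambda\cap B(z,R+C)$ that has the following property. For every field $u$ on $P$ there is a trivial field $r$ with
\[
\max_P|u-r|\le CR\sum_{e\subset P}|g_e(u)| .
\]
\end{lemma}

The proof is in Appendix~\ref{app:rigid}.

\section{The linearized model}\label{sec:linear}

\subsection{The limiting entropy}

For a crystal $\Lambda$, a $d\times d$ matrix $A$ and $M<\infty$, let $\mathsf P_R(\Lambda,A,M)$ be the set of admissible fields $u$ on $\Lambda\cap Q_R$ with $|u(x)-Ax|\le M$ for all $x$. Put $N_R=|\Lambda\cap Q_R|$ and
\begin{equation}\label{eq:c}
h(\Lambda,A)=\sup_M\limsup_{R\to\infty}\frac{\log\vol\mathsf P_R(\Lambda,A,M)}{N_R},\qquad
c_d=\sup_{\Lambda}\,\sup_{\tr A=1}h(\Lambda,A).
\end{equation}
By scaling,
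\begin{equation}\label{eq:scale}
h(\Lambda,A)\le c_d+d\log\tr A\qquad\text{whenever }\tr A>0 .
\end{equation}

\begin{proposition}[Domination by a product of exponentials]\label{prop:finite}
We have $-\infty<c_d\le d-d\log(d\lambda)-\log v_0$.
\end{proposition}

\begin{proof}
Every field within $1/(2d)$ of $x\mapsto x/d$ is admissible, so $c_d>-\infty$.

Let $\tr A=1$ and $u\in\mathsf P_R(\Lambda,A,M)$. By (C1), the linear part of $u$ contributes $1/\lambda$ per site to the sum of the gaps, and the bounded part contributes only boundary terms. Thus $\lambda\sum_eg_e(u)=N_R+O(R^{d-1})$.

Attach each site $x$ to the $d$ neighbors $x-b_i$, or, if $d=3$, to its three neighbors in the layer below. For each $x$ whose attached neighbors lie in $Q_R$, replace the variable $u(x)$ by the $d$ corresponding gaps. This change of variables is block triangular, with Jacobian $v_0$ per site. The other $O(R^{d-1})$ sites range over balls of radius $M$. Therefore
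\[
\vol\mathsf P_R\le e^{dN_R+O(R^{d-1})}\int_{\mathsf P_R}\prod_ee^{-d\lambda g_e(u)}\,du
\le e^{dN_R+O(R^{d-1})}\,\bigl(v_0(d\lambda)^d\bigr)^{-N_R},
\]
where we discarded the unused factors and integrated each remaining gap over $[0,\infty)$.
\end{proof}

\subsection{Bricks with a free boundary}

The fields in \eqref{eq:c} stay near a linear map, but a block cut out of a hard-sphere configuration can deform freely. We now show that this freedom does not increase the entropy. Fix integers $\ell\ge H\ge4$.

For $d\ne3$, a \emph{brick} $\Bk$ is a translate of $\{\sum_in_ib_i:0\le n_i<\ell\}$ inside the crystal. The \emph{cost} of a field on $\Bk$ is
\[
\cost_\Bk(u)=\lambda\sum_{e\subset\Bk}g_e(u).
\]
For $d=3$, let $D=\{n_1b_1+n_2b_2:0\le n_i<\ell\}$. Fix a vertical line and, in each layer $j$, a site $\xi_j$ within distance one of it. A brick is the union of the sets $\Bk_j=\xi_j+\zeta+D$ over $H$ consecutive values of $j$, where $\zeta\in\Gamma$. Its cost charges every layer for the most expanded one:
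\[
\cost_\Bk(u)=\lambda\Bigl(\sum_{e\subset\Bk\text{ not horizontal}}g_e(u)+H\max_j\sum_{e\subset\Bk_j}g_e(u)\Bigr).
\]
In all cases, $\partial\Bk$ denotes the sites of $\Bk$ that have a neighbor outside $\Bk$. We have $|\partial\Bk|\le C|\Bk|/H$.

\begin{proposition}[Brick estimate]\label{prop:brick}
For every brick $\Bk$ and every $T\ge2$,
\[
\int\one\{u\text{ is admissible on }\Bk,\ \max|u|\le T\}\,e^{-d\cost_\Bk(u)}\,du\le\exp\Bigl\{|\Bk|\Bigl(c_d-d+\frac{C\log T}H\Bigr)\Bigr\}.
\]
\end{proposition}

\begin{proof}
Partition $\R^d$ into cubes of diameter one, and sort the fields in the domain of integration according to the cubes that contain $u(x)$, $x\in\partial\Bk$. There are at most $\exp(C|\Bk|\log T/H)$ classes, and each is bounded and convex. Let $K$ be a class of positive volume, let $u^*\in K$, and put $t=\cost_\Bk(u^*)/|\Bk|$. We will show that
\begin{equation}\label{eq:class}
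\log\vol K\le|\Bk|\bigl(c_d+d\log(t+C/H)\bigr).
\end{equation}
Since $\log a\le a-1$, this gives $\vol(K)\,e^{-d\cost_\Bk(u^*)}\le\exp\{|\Bk|(c_d-d+C/H)\}$. Taking the supremum over $u^*\in K$ and summing over the classes proves the proposition.

\paragraph{Symmetrization.}
For $d\ne3$, let $\Sigma$ be the whole lattice, $G$ its isometry group, and $\Pi$ the group of translations by $\ell$ times a lattice vector. For $d=3$, let $\Sigma$ be the union of the $H$ layers that meet $\Bk$, and let $\Pi=\ell\Gamma$. In this case $G$ is generated by $\Gamma$ and the rotation through $2\pi/3$ about the vertical line through a site; it preserves each layer. In both cases, $\Pi$ is normal of finite index in $G$, and the $\Pi$-translates of $\Bk$ tile $\Sigma$.

For $d\ne3$, the contacts form one $G$-orbit, with $\tau|\Bk|/2$ contacts per period. For $d=3$, there is one orbit for each layer and one for each pair of consecutive layers, each with $3\ell^2$ contacts per period. Call a contact a \emph{seam} if it joins two tiles. Seams make up a fraction at most $C/\ell$ of each orbit.

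Let $\bar u$ be the $\Pi$-periodic extension of $u^*$. Let $\mathcal K$ be the set of fields on $\Sigma$ that restrict on every tile to a translate of an element of $K$, chosen separately for each tile. If $u\in\mathcal K$, then $|u-\bar u|\le1$ on the boundary of each tile. Hence $g_e(u)\ge0$ inside the tiles, and $g_e(u)\ge g_e(\bar u)-2$ on the seams. Equivalently,
\begin{equation}\label{eq:seam}
g_e(u-\bar u)\ge-g_e(\bar u)\,\one\{e\text{ is not a seam}\}-2\cdot\one\{e\text{ is a seam}\}.
\end{equation}
An isometry $\sigma\in G$ acts on fields by moving the sites and applying its linear part to the values. This action preserves volume, and $g_{\sigma e}(\sigma u)=g_e(u)$. Define the Minkowski average
\[
\mathcal M=\frac1{|G/\Pi|}\sum_{\sigma\in G/\Pi}\sigma(\mathcal K-\bar u).
\]
Its elements are uniformly bounded. Averaging \eqref{eq:seam} over $\sigma$ gives
\begin{equation}\label{eq:avg}
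g_e(\varphi)\ge-\bar g_e-C/\ell\qquad\text{for all }\varphi\in\mathcal M.
\end{equation}
Here $\bar g_e$ is the sum of the gaps of $u^*$ over the contacts of $\Bk$ in the orbit of $e$, divided by the size of that orbit per period.

\paragraph{Restoring the constraints.}
For $d\ne3$, we have $\bar g_e=t/d$. Put $A=(t/d+C/\ell)I$ and $\psi(x)=Ax$. Then $\psi+\varphi$ is admissible for every $\varphi\in\mathcal M$.

For $d=3$, stack translates of $\Sigma$ periodically to form a Barlow packing. Extend $\mathcal M$ to it by choosing an element separately in each translate. The top and bottom layers of $\Bk$ lie in $\partial\Bk$, so $|\varphi|\le1$ on the top and bottom layers of $\Sigma$. Thus $g_e(\varphi)\ge-2$ on contacts between consecutive translates.

Let $\beta$ be the maximum of $\bar g_e+C/\ell$ over horizontal contacts. Let $\mu_j$ equal $\bar g_e+C/\ell$ for the contacts between layers $j$ and $j+1$ if these layers lie in the same translate, and let $\mu_j=2$ otherwise. Define $\psi$ on layer $j$ to have horizontal part $\beta x_{\rm hor}$ and vertical part $\psi_j$, where
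\[
\beta/3+\sqrt{2/3}\,(\psi_{j+1}-\psi_j)=\mu_j .
\]
The gaps of $\psi$ are $\beta$ within layers and $\mu_j$ between layers, so $\psi+\varphi$ is admissible. The sequence $\mu_j$ is periodic, with mean $\bar\mu$, say. Hence $\psi(x)-Ax$ is bounded for $A=\operatorname{diag}(\beta,\beta,\frac32\bar\mu-\frac12\beta)$. Since $\lambda=1/2$ and $|\Bk|=H\ell^2$, the definition of the cost gives $\tr A=\frac32(\beta+\bar\mu)\le t+C/H$.

In both cases we have a crystal $\Lambda$ and a matrix $A$ with $0<\tr A\le t+C/H$. For some $M$ independent of $R$, the restriction of $\psi+\mathcal M$ to $Q_R$ lies in $\mathsf P_R(\Lambda,A,M)$.

\paragraph{Comparing volumes.}
The set $\mathcal M$ is a Minkowski average of finitely many sets, each of which is a product over tiles of congruent copies of $K$. The restriction of such a product to $Q_R$ has volume at least $\vol(K)^{N_R/|\Bk|}e^{-O(R^{d-1})}$. Indeed, a tile cut by the boundary of $Q_R$ contributes one of finitely many projections of $K$, all of positive volume. By Lemma~\ref{lem:BM}, the same lower bound holds for $\mathcal M$. Thus $h(\Lambda,A)\ge|\Bk|^{-1}\log\vol K$, and \eqref{eq:scale} gives \eqref{eq:class}.
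\end{proof}

\subsection{Tiling a cube by bricks}

From now on, $L$ is large and
\[
H=\lceil\log^2L\rceil,\qquad\ell=\lceil\sqrt L\,\rceil .
\]
For $d\ne3$, we fix one periodic tiling of the crystal by bricks. For $d=3$, we group the layers into slabs of height $H$ and let $\zeta$ run over a coset of $\ell\Gamma$, which gives $\ell^2$ tilings. We call these the \emph{standard tilings}. For a cube $Q$ of side $L$, let $Q^\circ$ and $Q^+$ be the concentric cubes of sides $L-2$ and $L+2$.

\begin{lemma}[Cost of a tiling]\label{lem:tiling}
Let $Q$ be a cube of side $L$ and center $z$, and let $u$ be admissible on $\Lambda\cap B(z,dL)$. Then some standard tiling satisfies
\[
\sum_{\Bk\subset Q^\circ}\cost_\Bk(u)\le\lambda\sum_{e\subset Q^\circ}g_e(u)+\frac CH\sum_{e\subset B(z,dL)}g_e(u).
\]
\end{lemma}

\begin{proof}
This is immediate for $d\ne3$. For $d=3$, we show that the layers of a brick expand by nearly equal amounts. Let $\xi^0+D$ be the lowest layer of a brick $\Bk\subset Q^\circ$. For sites $\xi\in B(\xi^0,2H^2)$, put
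\[
F(\xi)=\sum_{e\subset\xi+D}g_e(u)\ge0 .
\]
Let $\partial D$ be the set of points with fewer than six neighbors in $D$. The six unit vectors of $\Gamma$ sum to zero, so $F(\xi)=\sum_{x\in\partial D}\ip{f_x}{u(\xi+x)}$, with vectors $f_x$ that do not depend on $\xi$ and satisfy $|f_x|\le6$. Apply Lemma~\ref{lem:rigid} to each ball $B(\xi^0+x,2H^2)$, and replace $u$ by the resulting trivial field in the corresponding term. We obtain an affine function $\alpha$ on $\R^3$ such that
\[
|F(\xi)-\alpha(\xi)|\le\Delta_\Bk:=CH^2\sum_{x\in\partial D}\ \sum_{e\subset B(\xi^0+x,\,3H^2)}g_e(u).
\]
The affine function $\alpha+\Delta_\Bk$ is non-negative at the sites in $B(\xi^0,2H^2)$, and hence on the whole ball $B(\xi^0,H^2)$. Its values on $B(\xi^0,2H)$ therefore agree up to a factor $1+C/H$. This last ball contains the base points $\xi_j+\zeta$ of all the layers of $\Bk$. It follows that
\[
\cost_\Bk(u)\le\Bigl(1+\frac CH\Bigr)\lambda\sum_{e\subset\Bk}g_e(u)+CH\Delta_\Bk .
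\]
Now sum over the bricks of all $\ell^2$ tilings. For fixed $x$, each site occurs at most once as $\xi^0+x$. So each contact occurs at most $CH^6|\partial D|\le CH^6\ell$ times in the double sums. The average of $\sum_\Bk H\Delta_\Bk$ over the tilings is thus at most $CH^9\ell^{-1}\sum_{e\subset B(z,dL)}g_e(u)$. Finally, $H^9/\ell\le1/H$ for large $L$.
\end{proof}

\section{The hard-sphere entropy}\label{sec:main}

\subsection{Assumptions}

A point $y$ of a packing $X$ is \emph{$(R,\eta)$-crystalline} if there is a crystal in which every site $x\in B(y,R)$ lies within $\eta$ of a point $y_x\in X$. We always take $\eta\le1/100$. By (C2), every point of $X\cap B(y,R-1)$ is then one of the $y_x$. A \emph{bond} is a pair $e=\{y,y'\}\subset X$ with $|y-y'|<1.1$, and its gap is $\delta_e=|y-y'|-1$. Near a crystalline point, the bonds correspond exactly to the contacts.

The two assumptions below concern every packing that is periodic under a cubic lattice, with $N$ points in a period of volume $v_0N(1+\eps)$, where $0\le\eps\le1$. All counts and sums are taken over one period.

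\begin{assumption}[Few defects]\label{ass:defect}
For all $R$ and $\eta>0$, at most $C_{R,\eta}\sqrt\eps\,N$ points fail to be $(R,\eta)$-crystalline.
\end{assumption}

\begin{assumption}[Sharp slope in the gaps]\label{ass:slope}
For all sufficiently small $\eta$, the set $\mathcal E$ of bonds that have a $(20,\eta)$-crystalline endpoint satisfies
\[
\lambda\sum_{e\in\mathcal E}\delta_e\le(1+C\eta)\,\eps N .
\]
\end{assumption}

\begin{remark}
Assumption~\ref{ass:slope} corresponds to the strictly negative boundary gradient in \cite{WCC}. A dilated crystal shows that its coefficient cannot be improved. The exact coefficient matters, because a smaller one would leave an $O(1)$ error in the entropy.
\end{remark}

\subsection{Decomposition on the good set}

Let $n$ be a multiple of $L$, and put $N=\lceil(n+1)^d/(v_0(1+\eps))\rceil$. A packing $X$ of $N$ points in $Q_n$ extends to a packing of period $n+1$ whose relative excess volume is at most $\eps$. The word ``crystalline'' will refer to this extension. Divide $Q_n$ into cubes of side $L$, and write $Q^-=Q-(0,\dots,0,L)$ for the predecessor of a cube $Q$.

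\begin{definition}[Good cube]
A cube $Q$ with center $z$ is \emph{good} if:
\begin{enumerate}
\item $B(z,2dL)\subset Q_n$, and $Q$ contains a point of $X$;
\item every point of $X\cap B(z,2dL)$ is $(2dL,\eta)$-crystalline;
\item the quantity $W_Q=\eps^{-1}\sum_{\text{bonds }e\subset B(z,2dL)}\delta_e$ is at most $\eps^{-1/3}$.
\end{enumerate}
\end{definition}

We take $\eta\le1/H$ small in terms of $L$, and then $\eps$ small in terms of $L$ and $\eta$.

\begin{lemma}[Concentration on good cubes]\label{lem:good}
Under Assumptions~\ref{ass:defect} and~\ref{ass:slope}, at most $C_L\eps^{1/3}N+O(n^{d-1})$ cubes are not good. Moreover, $\sum_{Q\text{ good}}W_Q\le CN$.
\end{lemma}

\begin{proof}
There are $O(n^{d-1})$ cubes near the boundary of $Q_n$. We can add a point at the center of every empty cube and still have a periodic packing, so at most $\eps N$ cubes are empty. By Assumption~\ref{ass:defect}, at most $C_L\sqrt\eps N$ cubes violate condition~2. Each bond lies in at most $C$ of the balls $B(z,2dL)$. By Assumption~\ref{ass:slope}, the sum of $W_Q$ over the cubes satisfying conditions 1 and 2 is therefore at most $CN$. At most $C\eps^{1/3}N$ of those cubes violate condition~3.
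\end{proof}

The next result describes a good cube in linear coordinates. The reference crystal is read off from the preceding cube. This is necessary, since a free rigid motion of each cube would cost a multiple of $\log(1/\eps)$ per cube.

\begin{theorem}[Decomposition on a good cube]\label{thm:decomp}
To each packing $Y^-$ in $Q^-$ one can measurably assign a list of at most $e^{CL}$ crystals, with the following property. If $Q$ is good for $X$ and $X\cap Q^-=Y^-$, then there are a crystal $\Lambda$ in the list and a field $u$ on $\Lambda\cap B(z,dL)$ such that:
\begin{itemize}
\item[(i)] The points
\begin{equation}\label{eq:chart}
y_x=x+\eps u(x)-\eps^{5/4}(x-z)
\end{equation}
belong to $X$, and $X\cap Q=\{y_x:x\in S\}$ for some $S$ with $\Lambda\cap Q^\circ\subset S\subset\Lambda\cap Q^+$.
\item[(ii)] $\max|u|\le L^{C_1}(1+W_Q)$, where $C_1\ge1$ depends only on $d$.
\item[(iii)] Each contact $e\subset B(z,dL)$ corresponds to a bond, and $0\le g_e(u)-\delta_e/\eps\le2\eps^{1/4}$. In particular, $u$ is admissible.
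\end{itemize}
\end{theorem}

By (iii), the weight $\exp(-d\lambda\sum_e\delta_e/\eps)$ of a good cube is the product $\prod_ee^{-d\lambda g_e(u)}$, up to a perturbation whose logarithm is at most $C\eps^{1/4}L^d$.

\begin{proof}
We will twice use an elementary fact. If a field $w$ moves the sites of a contact $e$ to distance $1+\delta_e$, then
\begin{equation}\label{eq:taylor}
|g_e(w)-\delta_e|\le2\max|w|^2 .
\end{equation}
This follows by expanding $(1+\delta_e)^2=1+2g_e(w)+|w(x')-w(x)|^2$ and using $|\delta_e|\le|w(x')-w(x)|$.

\paragraph{Closeness to a crystal.}
A crystalline point in $Q$ provides a crystal $\Lambda'$ and points $y_x$. Let $P\subset\Lambda'$ be given by Lemma~\ref{lem:rigid} for the ball $B(z,dL+2)$. Choose an isometry $\mathcal I$ that minimizes the $\ell^2(P)$ norm of $w(x)=\mathcal I^{-1}y_x-x$. Then $\|w\|\le\eta|P|^{1/2}$, and $w$ is orthogonal to the trivial fields by the first-order condition. Lemma~\ref{lem:rigid} and \eqref{eq:taylor} give $\|w\|\le L^C(\eps W_Q+\|w\|^2)$. For small $\eta$ we can absorb the quadratic term. Hence $|y_x-\mathcal Ix|\le L^C\eps W_Q$ on $P$.

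\paragraph{The list.}
Let $\Sigma_0=(0,b_1,\dots,b_d)$. A \emph{model} is the lattice generated by the $b_i$ or, if $d=3$, a Barlow packing with horizontal layers that contains $\Sigma_0$. Keep one model for each possible restriction to $B(0,4dL)$; there are at most $2^{CL}$. For each ordered $(d+1)$-tuple in $Y^-$, select measurably an isometry $\mathcal J$ that fits $\Sigma_0$ to the tuple in least squares. The list consists of the images of the models under these isometries.

There are a model $\Lambda_0$ and an isometry $\mathcal J'$ such that $\mathcal J'\Lambda_0$ agrees with $\mathcal I\Lambda'$ on $B(z,2dL)$ and $\mathcal J'\Sigma_0$ lies within distance $C$ of the center of $Q^-$. The points of $X$ that correspond to $\mathcal J'\Sigma_0$ form a tuple in $Y^-$. The isometry $\mathcal J$ selected for this tuple differs from $\mathcal J'$ by at most $L^C\eps W_Q$ on $\Sigma_0$. Both maps are affine, so the same holds on $B(0,4dL)$ with a larger $C$.

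\paragraph{Linear coordinates.}
Take $\Lambda=\mathcal J\Lambda_0$. After relabeling, every $x\in\Lambda\cap B(z,dL)$ lies within $L^C\eps W_Q\le L^C\eps^{2/3}$ of a point $y_x\in X$. Put $u_0(x)=(y_x-x)/\eps$. By \eqref{eq:taylor},
\[
|g_e(u_0)-\delta_e/\eps|\le L^C\eps^{1/3}\le\eps^{1/4}.
\]
The field $u(x)=u_0(x)+\eps^{1/4}(x-z)$ then satisfies (ii) and (iii), and (i) follows from (C2).
\end{proof}

\subsection{Main result}

\begin{theorem}[Entropy near close packing]\label{thm:main}
Under Assumptions~\ref{ass:defect} and~\ref{ass:slope},
\[
\lim_{\eps\to0}\bigl\{s(v_0(1+\eps))-d\log\eps\bigr\}=c_d .
\]
\end{theorem}

\begin{proof}
We prove the lower bound directly, and the upper bound by comparison with a product of conditional weights.

\paragraph{Lower bound.}
Fix $\Lambda$, $M$, and $A$ with $\tr A=1$. Choose $\eps'=\eps+O(\eps^2)$ such that $\det(I+\eps'A)=1+\eps$. For $u\in\mathsf P_R(\Lambda,A,M)$, let $y_x=x+\eps'u(x)$. On a contact $e=\{x,x'\}$,
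\[
|y_{x'}-y_x|\ge\ip{x'-x}{y_{x'}-y_x}=1+\eps'g_e(u)\ge1 .
\]
Any other pair is at distance at least $(1-\eps'\|A\|)\sqrt{3/2}-2\eps'M$, which exceeds one for small $\eps$. Distinct fields give distinct unordered configurations, all contained in $(I+\eps'A)Q_{R+2}$. Hence
\[
Z\bigl(N_R,(I+\eps'A)Q_{R+2}\bigr)\ge(\eps')^{dN_R}\vol\mathsf P_R(\Lambda,A,M).
\]
Let $R\to\infty$ using Lemma~\ref{lem:thermo}, then let $\eps\to0$, and then take the supremum over $M$, $A$ and $\Lambda$. This shows that the lower limit is at least $c_d$.

\paragraph{The conditional weights.}
On the finite subsets $Y$ of a cube $Q$, use the measure $dY=\sum_k\frac1{k!}dy_1\cdots dy_k$, which has total mass $e^{L^d}$. Then $Z(N,Q_n)$ is the $\prod_QdY_Q$-measure of the event that $\bigcup_QY_Q$ is a packing of $N$ points. Write $\theta=d\log(1/\eps)+d-c_d$, and define
\[
\Phi_Q(Y\mid Y^-)=e^{-L^d}+\sum_{\Lambda,S,\mathcal T}\ \sum_{m\ge1}\ \sum_{y:S\to Y}e^{\theta|S|-m/L}\,\Psi(u).
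\]
Here $\Lambda$ runs over the list of Theorem~\ref{thm:decomp}, which is empty if $Y^-$ is undefined or is not a packing. The set $S$ runs over the sets between $\Lambda\cap Q^\circ$ and $\Lambda\cap Q^+$, and $\mathcal T$ over the standard tilings. The map $y$ runs over bijections, and $u$ is the field on $S$ that it defines through \eqref{eq:chart}. Finally,
\[
\Psi(u)=\one\{\max|u|\le L^{C_1}m\}\prod_{\Bk\in\mathcal T,\ \Bk\subset Q^\circ}\one\{u\text{ is admissible on }\Bk\}\,e^{-d\cost_\Bk(u)} .
\]

\paragraph{The weights have small integrals.}
Summing over $y$ and integrating over $Y$ gives at most $\eps^{d|S|}\int\Psi(u)\,du$. At most $C\ell L^{d-1}\le CL^d/H$ sites of $S$ lie outside the bricks. We apply Proposition~\ref{prop:brick} to each brick and integrate the other sites over balls. This gives
\[
e^{\theta|S|}\eps^{d|S|}\int\Psi(u)\,du\le(L^{C_1}m)^q,\qquad q=CL^d/H .
\]
There are at most $e^{CL^{d-1}}$ triples $(\Lambda,S,\mathcal T)$, and $\sum_me^{-m/L}m^q\le2L(2Lq)^q$. Thus, uniformly in $Y^-$,
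\[
\int\Phi_Q(Y\mid Y^-)\,dY\le\exp(CL^d\log L/H).
\]
Integrating over the cubes in decreasing order of their last coordinate, we obtain
\begin{equation}\label{eq:mass}
\int\prod_Q\Phi_Q(Y_Q\mid Y_{Q^-})\,dY_Q\le\exp(CN\log L/H).
\end{equation}

\paragraph{The weights are large on every packing.}
Let $X\subset Q_n$ be a packing of $N$ points, and let $Y_Q=X\cap Q$. If $Q$ is good, keep the term of $\Phi_Q$ given by Theorem~\ref{thm:decomp} and Lemma~\ref{lem:tiling}, with $m=\lceil1+W_Q\rceil$. Using (iii), we get
\[
\log\Phi_Q\ge\theta|Y_Q|-\frac{d\lambda}\eps\sum_{\text{bonds }e\subset Q}\delta_e-\frac{C(W_Q+1)}H-C\eps^{1/4}L^d .
\]
If $Q$ is not good, then $|Y_Q|\le CL^d$ gives
\[
\log\Phi_Q\ge-L^d\ge\theta|Y_Q|-CL^d\log(1/\eps).
\]
Add these bounds, and use Lemma~\ref{lem:good}, Assumption~\ref{ass:slope} and $\eta\le1/H$. The result is
\begin{equation}\label{eq:large}
\frac1N\sum_Q\log\Phi_Q\ge\theta-d-\frac CH-C_L\eps^{1/4}-o(1),
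\end{equation}
where $o(1)$ refers to $n\to\infty$ and is uniform in $X$.

\paragraph{Finishing the proof.}
By \eqref{eq:mass}, \eqref{eq:large} and Markov's inequality,
\[
\frac1N\log Z(N,Q_n)\le d\log\eps+c_d+\frac{C\log L}H+C_L\eps^{1/4}+o(1).
\]
Let $n\to\infty$, then $\eps\to0$, and finally $L\to\infty$. Since $H\ge\log^2L$, the upper limit is at most $c_d$.
\end{proof}

\section{Applications to disks and spheres}\label{sec:app}

The following theorem is proved in Appendix~\ref{app:check}.

\begin{theorem}\label{thm:check}
Assumptions~\ref{ass:defect} and~\ref{ass:slope} hold for $d=2,3,8,24$.
\end{theorem}

\begin{corollary}[The free-volume law]\label{cor:pressure}
Let $d\in\{2,3,8,24\}$. As $\rho\uparrow\rho_{\rm cp}$, the hard-sphere system satisfies
\[
s(1/\rho)=d\log\Bigl(1-\frac\rho{\rho_{\rm cp}}\Bigr)+c_d+o(1),\qquad
\frac p\rho=\frac{d+o(1)}{1-\rho/\rho_{\rm cp}} .
\]
In terms of the activity $z$, given by $\log z=p/\rho-s$, the density is
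\[
\rho=\rho_{\rm cp}\Bigl(1-\frac{d+o(1)}{\log z}\Bigr).
\]
\end{corollary}

\begin{proof}
Since $1-\rho/\rho_{\rm cp}=\eps/(1+\eps)$, the first formula follows from Theorems~\ref{thm:main} and~\ref{thm:check}. Put $\phi(\eps)=s(v_0(1+\eps))$. For fixed $0<t<1$, concavity gives
\[
\frac{\phi((1+t)\eps)-\phi(\eps)}t\le\eps v_0\,p\le\frac{\phi(\eps)-\phi((1-t)\eps)}t .
\]
As $\eps\to0$, the two sides converge to $d\log(1+t)/t$ and $-d\log(1-t)/t$. Letting $t\to0$ shows that $\eps v_0p\to d$, which is the second formula. The third follows because $s=o(1/\eps)$.
\end{proof}

\section{Conclusion}

We have proved the free-volume law for infinite systems of hard spheres in dimensions $2$, $3$, $8$ and $24$, and expressed the constant term of the entropy through polytope volumes. The argument uses the exponential structure of the gaps only on blocks of bounded size, so it does not require the system to be ordered on large scales.

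Two questions remain open. The first is whether the error in the pressure is bounded, as the expansions in \cite{SW,SSK} predict. The second is which stacking attains $c_3$. By \eqref{eq:c}, this is now a question about the volumes of explicit convex sets.

\appendix

\section{Proof of Lemma~\ref{lem:rigid}}\label{app:rigid}

Call a finite set of sites \emph{rigid} if every field on it with zero gaps is trivial. We first show that each site $x$ lies in a rigid set $P_x$ with $\Lambda\cap B(x,3)\subset P_x\subset B(x,C)$.

\paragraph{Dimensions 2 and 3.}
Triangles, tetrahedra and octahedra are rigid \cite{Dehn}. A trivial field that vanishes on a hyperplane is zero, so gluing two rigid sets along a facet gives a rigid set. We take $P_x$ to be the vertex set of the tiles that meet the open ball of radius $4$ around $x$.

\paragraph{Dimensions 8 and 24.}
Take $x=0$. We use two facts from \cite{DGS}. First, the unit vectors of $\Lambda$ form a spherical $4$-design. Hence a quadratic form that vanishes on all of them is zero. Second, for a unit vector $b\in\Lambda$, the unit vectors $a\in\Lambda$ with $\ip ab=1/2$ project to a spherical $2$-design in $b^\perp$. Together with $b$, they therefore span $\R^d$.

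Suppose that $u$ has zero gaps in a large ball $B(0,R')$. Write $u_a=\ip au$, and let $T_a$ be the shift by $a$, so that $(T_a-1)u_a=0$. If $\ip ab=1/2$, then $c=a-b$ is a unit vector and $u_a=u_b+u_c$. Hence $(T_b-1)(T_c-1)u_a=0$. Since $T_cu_a=T_b^{-1}u_a$, this gives $(T_b-1)^2u_a=0$. By the spanning property, $(T_b-1)^2u=0$ in $B(0,R'-C)$ for every unit vector $b\in\Lambda$.

Taking $b=b_1,\dots,b_d$, we see that on a large parallelepiped $u$ agrees with a polynomial map $q$ of degree at most one in each lattice coordinate. The polynomial $\ip a{q(y+a)-q(y)}$ vanishes on a large grid, so it is zero. Then $t\mapsto\ip a{q(y+ta)}$ is a periodic polynomial, and $\ip a{\nabla q(y)\,a}=0$ for all unit $a\in\Lambda$. So $\nabla q$ is skew-symmetric everywhere, and $q$ is trivial. Thus $u$ is trivial on any prescribed ball $B(0,R_*)$, once $R'$ is large.

For any direction $\nu$, the unit vectors $a\in\Lambda$ with $\ip a\nu<0$ span $\R^d$. Otherwise a non-zero quadratic form $\ip a\nu\ip a{\nu'}$ would vanish on all unit vectors of $\Lambda$. By compactness, we can choose $R_*$ so that for every site $y$ with $|y|>R_*$, the unit vectors $a\in\Lambda$ with $|y+a|<|y|$ span $\R^d$. The value $u(y)$ is then determined by the values at sites closer to the origin. By induction on $|y|$, $u$ is trivial on $B(0,R')$. So we may take $P_0=\Lambda\cap B(0,R')$.

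\paragraph{Chaining.}
Let $P$ be the union of the $P_x$ over $x\in\Lambda\cap B(z,R)$. There are finitely many $P_x$ up to isometry. Hence there are trivial fields $r_x$ with $|u-r_x|\le C\Theta_x$ on $P_x$, where $\Theta_x=\sum_{e\subset P_x}|g_e(u)|$. If $|x-x'|\le2$, then $P_x\cap P_{x'}$ contains $x$ and all its neighbors. So the affine map $r_x-r_{x'}$ is bounded by $CR(\Theta_x+\Theta_{x'})$ on $P$. By (C2), any two sites in $B(z,R)$ are joined by a chain of distinct sites in that ball with steps of length at most $2$. Each contact lies in at most $C$ of the sets $P_x$. Summing along a chain proves the lemma, with $r$ equal to any one of the $r_x$. \qed

\section{Checking the assumptions}\label{app:check}

This appendix proves Theorem~\ref{thm:check}.

\subsection{Two reductions}

A packing is \emph{saturated} if no point can be added to it. We can saturate a periodic packing periodically. This adds at most $\eps N$ points per period and does not increase the excess volume. Crystalline points remain crystalline. Conversely, a point that is $(R,\eta)$-crystalline after saturation was so before, unless a new point lies within distance $R+1$ of it. It therefore suffices to treat saturated packings. In such a packing, the Voronoi cell $\Omega_y$ lies in $B(y,1)$ and is determined by the points within distance $2$ of $y$.

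Call $y\in X$ \emph{$\theta$-kissing} if, in some crystal through $y$, each neighbor of $y$ is within $\theta$ of a point of $X$. For $d=8,24$, let $\mathcal D$ be the set of lengths of non-zero lattice vectors. Thus $\mathcal D=\{\sqrt k:k\ge1\}$ for $d=8$, and $\mathcal D=\{\sqrt{k/2}:k\ge2\}$ for $d=24$. Let $\dev_R(y)$ be the maximum of $\operatorname{dist}(|y'-y''|,\mathcal D)$ over distinct $y',y''\in X\cap B(y,R)$.

\begin{lemma}\label{lem:compact}
For all $R$ and $\eta>0$, there are $R'$ and $\theta>0$ with the following property. If every point of $X\cap B(y,R')$ is $\theta$-kissing and, for $d=8,24$, also $\dev_{R'}(y)\le\theta$, then $y$ is $(R,\eta)$-crystalline.
\end{lemma}

\begin{proof}
Suppose not, and take a local limit of counterexamples with $y=0$, $R'\to\infty$ and $\theta\to0$. In the limit, every point is $0$-kissing. It suffices to show that the limit is a crystal. This is clear for $d=2$, and for $d=3$ it is proved in \cite[Section 1.3]{Hales12}.

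For $d=8,24$, all distances in the limit lie in $\mathcal D$. After scaling by $\sqrt2$ or $2$, respectively, the limit therefore generates an even integral lattice. This lattice contains the unimodular lattice generated by the neighbors of $0$, so the two are equal. Every point has all $\tau$ of its neighbors, so the limit is the whole lattice.
\end{proof}

To prove Assumption~\ref{ass:defect}, it is thus enough to show that at most $C_\theta\sqrt\eps N$ points fail to be $\theta$-kissing and, for $d=8,24$, that at most $C_{R',\theta}\sqrt\eps N$ points have $\dev_{R'}>\theta$.

\subsection{Dimension 2}

\paragraph{Assumption~\ref{ass:defect}.}
Every Voronoi cell has area at least $v_0$, with equality only for the regular hexagon of inradius $1/2$ \cite{FT}. By compactness, a point that is not $\theta$-kissing has a cell of area at least $v_0+1/C_\theta$. So there are at most $C_\theta\eps N$ such points.

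\paragraph{Assumption~\ref{ass:slope}.}
Following \cite{CW}, take a periodic Delaunay triangulation. It has $2N$ triangles per period. Each has sides at least one and circumradius at most one, so its largest angle lies in $[\pi/3,2\pi/3]$ and its area is at least $\sqrt3/4=v_0/2$. Every bond of $\mathcal E$ lies in two nearly equilateral Delaunay triangles. By Taylor expansion, such a triangle has area at least $v_0/2+(\sqrt3/6-C\eta)\sum\delta_e$, where the sum is over its sides. Hence
\[
v_0\eps N\ge(\sqrt3/3-C\eta)\sum_{e\in\mathcal E}\delta_e ,
\]
and $\sqrt3/3=\lambda v_0$.

\subsection{Dimension 3}

\paragraph{Assumption~\ref{ass:defect}.}
We use the Hales--Ferguson theorem as stated in \cite[Section 1]{Hales05}. Each point $y$ of a saturated packing has a \emph{decomposition star}, which records the positions of the points near $y$. The stars lie in a compact space that carries a continuous score $\sigma$. At a maximizer of $\sigma$, the points within distance $1.255$ of $y$ form the face-centered cubic or the hexagonal close-packed kissing arrangement. For a periodic packing, the negligibility of the correction term in that theorem states that
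\[
\sum_y\bigl(\max\sigma-\sigma(y)\bigr)\le C\eps N .
\]
By compactness, each point that is not $\theta$-kissing contributes at least $1/C_\theta$ to this sum. So there are at most $C_\theta\eps N$ such points.

\paragraph{Marchal cells.}
For Assumption~\ref{ass:slope} we use the decomposition of \cite[Sections 6.2--6.4]{Hales12}, rescaled to diameter one. Consider a list $(y_0,\dots,y_3)$ in $X$ for which $F_i=\Omega_{y_0}\cap\dots\cap\Omega_{y_i}$ has dimension $3-i$. Put $\omega_0=y_0$, and let $\omega_i$ be the point of $F_i$ closest to $\omega_{i-1}$. Each list generates \emph{Marchal cells}, which by construction lie in the convex hull of the $y_i$ and the $\omega_i$. The cells tile space up to a null set. Their solid angles at a point of $X$ add up to $4\pi$, and their dihedral angles along a pair at distance less than $\sqrt2$ add up to $2\pi$.

Let $\mathsf L(t)=\max\{0,(1.26-t)/0.26\}$. For certain constants $m_1,m_2>0$ with $m_1-12m_2=v_0$, define
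\begin{equation}\label{eq:gamma}
\gamma(Y)=\vol Y-\frac{m_1}{4\pi}\sum_y\operatorname{sol}(Y,y)+\frac{m_2}\pi\sum_e\operatorname{dih}(Y,e)\,\mathsf L(|e|),
\end{equation}
where the sums run over the vertices of the cell $Y$ that belong to $X$ and the edges between them. A cell is \emph{critical} if one of these edges has length in a certain subinterval of $[1.23,1.33]$. The following results are proved in \cite{Hales12}.
\begin{itemize}
\item[(H1)] $\gamma(Y)\ge0$ if $Y$ is not critical.
\item[(H2)] The sum of $\gamma$ over the critical cells in a period is non-negative. This is the cell cluster inequality, summed over the clusters.
\item[(H3)] $\mathcal L(y):=\sum_{y'\ne y}\mathsf L(|y'-y|)\le12$ for every $y\in X$.
\end{itemize}
Summing \eqref{eq:gamma} over a period gives
\begin{equation}\label{eq:identity}
v_0\eps N=\sum_Y\gamma(Y)+m_2\sum_y\bigl(12-\mathcal L(y)\bigr).
\end{equation}

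\paragraph{Cells near a crystalline point.}
Near a $(20,\eta)$-crystalline point, the bonds are the edges of a tiling by slightly perturbed tetrahedra and octahedra. We claim that, for small $\eta$, each of these tiles is a union of non-critical cells.

In a Barlow packing, the only points with four or more nearest sites are the centers of the tiles. So, by compactness, the Voronoi vertex $\omega_3$ of a nearby list is close to the center of a tile $T$, and $y_0,\dots,y_3$ are vertices of $T$. Let $i\in\{1,2\}$. If $y_0,\dots,y_i$ span an edge or a face of $T$, then $\omega_i$ is its midpoint or its circumcenter, which lies in $T$. Otherwise they include two opposite vertices of an octahedron, and all of $F_i$ is close to the center of $T$. Since $T$ is convex, it contains every cell generated by the list. The edges of these cells have lengths close to $1$ or $\sqrt2$, so the cells are not critical. This proves the claim.

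Volumes and angles are additive, so the sum $\gamma(T)$ over the cells in $T$ is given by \eqref{eq:gamma} with $Y=T$. The edge lengths are local coordinates for the shape of a tetrahedron or an octahedron \cite{Dehn}, and $\gamma(T)$ is a smooth function of them. It is non-negative by (H1). It vanishes on the regular tiles, by \eqref{eq:identity} applied to the face-centered cubic lattice. The symmetries of a regular tile are transitive on its edges. Hence
\[
\gamma(T)=\bigl(\alpha_T+O(\eta)\bigr)\sum_{e\subset T}\delta_e ,
\]
where $\alpha_T$ is one of two constants $\alpha_{\rm tet},\alpha_{\rm oct}\ge0$.

\paragraph{Assumption~\ref{ass:slope}.}
Consider the tiles that contain a bond of $\mathcal E$. Each vertex $y$ of such a tile has exactly twelve other points within distance $1.26$, so
\[
12-\mathcal L(y)=\frac1{0.26}\sum_{e\ni y}\delta_e .
\]
By (H1)--(H3), we may drop all other cells and all other points from the right side of \eqref{eq:identity} and obtain a lower bound. Keeping only the point terms shows that the gaps of all edges of these tiles add up to at most $C\eps N$. Keeping the tile terms as well, and using (C4), we get
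\[
v_0\eps N\ge\alpha\sum_{e\in\mathcal E}\delta_e-C\eta\,\eps N,\qquad\alpha=2\alpha_{\rm tet}+2\alpha_{\rm oct}+\frac{2m_2}{0.26}.
\]
To find $\alpha$, apply \eqref{eq:identity} to the face-centered cubic lattice dilated by $1+\delta$. This gives $3v_0\delta=6\alpha\delta+O(\delta^2)$. Thus $\alpha=v_0/2=\lambda v_0$, as required.

\subsection{Dimensions 8 and 24}

We use the auxiliary functions of \cite{Via,CKMRV} for the Cohn--Elkies bound \cite{CE}. In our normalization, $f$ is a radial Schwartz function with
\[
f(0)=1,\qquad\hat f(0)=v_0,\qquad\hat f\ge0,\qquad f(r)\le0\ \text{ for }r\ge1 .
\]
Its transform $\hat f$ vanishes at the non-zero vectors of the dual lattice. For $r>1$, the function $f(r)$ is the product of a nowhere vanishing Laplace transform and the square of a sine whose zeros there are the points of $\mathcal D$. So its zeros in $(1,\infty)$ are exactly these points, and they are double zeros. Also $f(1)=0$.

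As in \cite{CM}, differentiate the Poisson formula $\sum_{x\in\Lambda}f(tx)=v_0^{-1}t^{-d}\sum_{k\in\Lambda^*}\hat f(k/t)$ at $t=1$. The double zeros contribute nothing, and we obtain $f'(1)=-d/\tau$. For a periodic packing, Poisson summation gives $\sum_y\sum_{y'\in X}f(y'-y)\ge N/(1+\eps)$, where $y$ runs over a period. Hence
\begin{equation}\label{eq:LP}
\sum_y\sum_{y'\ne y}|f(y'-y)|\le\eps N .
\end{equation}

\paragraph{Assumption~\ref{ass:slope}.}
A bond in $\mathcal E$ has $\delta_e\le2\eta$ and occurs twice in \eqref{eq:LP}. It therefore contributes at least $(2d/\tau-C\eta)\delta_e=(\lambda-C\eta)\delta_e$.

\paragraph{Assumption~\ref{ass:defect}.}
The description of the zeros of $f$ and \eqref{eq:LP} give
\begin{equation}\label{eq:dev}
\sum_y\dev_R(y)^2\le C_R\,\eps N .
\end{equation}
It remains to count the points that are not $\theta$-kissing.

Suppose that $\dev_3(y)$ is less than a small constant $\kappa$. The Gram matrix of the vectors $y'-y$, $y'\in X\cap B(y,3)$, is then within $C\dev_3(y)$ of one of finitely many matrices determined by distances in $\mathcal D$. For small $\kappa$, that matrix is positive semidefinite of rank at most $d$, since these conditions are closed. By saturation, $d$ of the vectors form a basis with determinant bounded below. So the vectors depend on their Gram matrix in a Lipschitz way, up to an orthogonal map. We conclude that they lie within $C\dev_3(y)$ of a configuration $V\ni0$ whose distances all lie in $\mathcal D$.

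Let $\Omega_V$ be the Voronoi cell of $0$ in $V$. Both $\Omega_V$ and $\Omega_y-y$ lie between the balls of radii $1/2$ and $2$, and their defining half-spaces differ by $C\dev_3(y)$. Thus
\[
\vol\Omega_y\ge\vol\Omega_V-C\dev_3(y).
\]
The set $V$ generates a lattice $\Gamma_V$, which is even and integral after scaling by $\sqrt2$ or $2$. So $\Gamma_V$ has covolume at least $v_0$. Its Voronoi cell is contained in $\Omega_V$, and hence $\vol\Omega_V\ge v_0$.

If equality holds, then the scaled lattice is unimodular and the two cells coincide. Every shortest vector of $\Gamma_V$ defines a facet, so it belongs to $V$ and has length at least one. By the uniqueness of the $E_8$ and Leech lattices \cite{CS}, $\Gamma_V$ is a crystal, and $y$ is $C\dev_3(y)$-kissing. If equality fails, then $\vol\Omega_V\ge v_0+1/C$, since there are finitely many $V$ up to isometry.

Let $N'$ be the number of points for which equality fails. Summing over a period gives
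\[
v_0\eps N=\sum_y(\vol\Omega_y-v_0)\ge\frac{N'}C-C\sum_y\dev_3(y)-v_0\,\bigl|\{y:\dev_3(y)\ge\kappa\}\bigr| .
\]
By \eqref{eq:dev} and the Cauchy--Schwarz inequality, $N'\le C\sqrt\eps N$. Every other point that is not $\theta$-kissing has $\dev_3(y)\ge\min\{\kappa,\theta/C\}$, and by \eqref{eq:dev} there are at most $C_\theta\eps N$ of these. Together with Lemma~\ref{lem:compact}, this proves Assumption~\ref{ass:defect} and completes the proof of Theorem~\ref{thm:check}. \qed

\end{document}
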